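\documentclass[12pt,a4paper,british]{amsart}
\usepackage{babel}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Nv}{\mathcal{N}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Int}{\operatorname{Int}}
\renewcommand{\to}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Torelli groups of non-orientable surfaces]{The cohomological dimension of the Torelli groups of non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


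\begin{abstract}
Let $N_g$ be the closed non-orientable surface of genus $g\geq 3$. By combining its orientable double covering with the cohomological dimensions of surface braid groups, we prove that the Torelli group of $N_g$ has cohomological dimension $\lfloor 3g/2\rfloor-4$. We then show that if $g\geq 4$, the rational homology of this group is infinite dimensional in the top degree. These are the non-orientable counterparts of theorems of Bestvina, Bux and Margalit. Finally, we show that the Torelli group of $N_4$ is not finitely generated, and we compute the cohomological dimension in the presence of marked points.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a closed, connected surface, and let $MCG(\Sigma;k)$ be its mapping class group relative to a set of $k\geq 0$ marked points. Homeomorphisms are required to preserve orientation if $\Sigma$ is orientable, and $k$ is omitted if it is zero. We write $PMCG(\Sigma;k)$ for the subgroup that fixes each marked point, and $B_k(\Sigma)$ (resp.\ $P_k(\Sigma)$) for the braid group (resp.\ pure braid group) of $\Sigma$ on $k$ strings. The \emph{Torelli group} of $\Sigma$ is:
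\begin{equation*}
\I(\Sigma)=\Ker\bigl(MCG(\Sigma)\to \operatorname{Aut}(H_1(\Sigma;\Z))\bigr),
\end{equation*}
and $\I(\Sigma;k)$ will denote its inverse image in $MCG(\Sigma;k)$. Let $S_g$ be the orientable surface of genus $g$, and let $N_g$ be the connected sum of $g$ projective planes. The (virtual) cohomological dimension of a group $G$ is written $\cd(G)$ (resp.\ $\vcd(G)$).

The finiteness properties of $\I(S_g)$ have a long history. This group is finitely generated if $g\geq 3$~\cite{Jo}, but not if $g=2$~\cite{MM}, in which case it is free~\cite{Me}. Mess asked for the largest degree in which it has non-trivial homology~\cite[Problem~2.9]{Ki}. His question was answered by Bestvina, Bux and Margalit~\cite{BBM}, who proved that for all $g\geq 2$:
\begin{equation}\label{eq:bbm}
\cd(\I(S_g))=3g-5,
\end{equation}
and that the homology in this degree is infinitely generated. The same problem for the hyperelliptic Torelli group was solved in~\cite{BCM}.

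Much less is known for non-orientable surfaces. The group $\I(N_3)$ is trivial~\cite{BC}, and a normal generating set of $\I(N_g)$ for $g\geq 4$ was found by Hirose and Kobayashi~\cite{HK}. The orientable double covering gives rise to an embedding of $\I(N_g)$ in $\I(S_{g-1})$~\cite{Ga}, so $\cd(\I(N_g))\leq 3g-8$ by~(\ref{eq:bbm}). The equality $\vcd(MCG(N_g))=2g-5$, due to Ivanov~\cite{Iv}, improves this bound to $2g-5$. To our knowledge, the exact value has not been determined for any $g\geq 4$. The main aim of this paper is to answer Mess' question for all closed non-orientable surfaces. For $g\geq 3$, we set:
\begin{equation*}
d(g)=\left\lfloor \frac{3g}{2}\right\rfloor-4.
\end{equation*}

\begin{theorem}\label{th:cd}
If $g\geq 3$ then $\cd(\I(N_g))=d(g)$.
\end{theorem}

So the cohomological dimension of $\I(N_g)$ is the integer part of half of that of $\I(S_{g-1})$. The lower bound in Theorem~\ref{th:cd} comes from the following stronger statement.

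\begin{theorem}\label{th:top}
If $g\geq 4$ then $H_{d(g)}(\I(N_g);\Q)$ is infinite dimensional. In particular, $\I(N_g)$ does not admit a finite classifying space.
\end{theorem}

In genus $4$, the same methods decide the question of finite generation, and yield an analogue of the theorem of McCullough and Miller~\cite{MM}. We do not decide whether $\I(N_g)$ is finitely generated for $g\geq 5$.

\begin{proposition}\label{prop:four}
The vector space $H_1(\I(N_4);\Q)$ is infinite dimensional. Hence $\I(N_4)$ is not finitely generated.
\end{proposition}

We also obtain the dimension for surfaces with marked points.

\begin{corollary}\label{cor:marked}
If $g\geq 3$ and $k\geq 1$ then $\cd(\I(N_g;k))=\lfloor 3g/2\rfloor+k-3$.
\end{corollary}

Our starting point is the method used by Gon\c{c}alves, Guaschi and Maldonado~\cite{GGM} to study $MCG(N_g;k)$: mapping classes are lifted to the orientable double covering, and dimensions are estimated by means of the braid groups that appear in the Birman exact sequence. We apply it to the stabilisers of multicurves. The double covering tells us which multitwists belong to the Torelli group, and the dimensions computed in~\cite{GGM} control the complementary subsurfaces. The plan of assembling such stabilisers by an equivariant spectral sequence, and of constructing top-dimensional homology by induction on the genus, is that of~\cite{BBM}. In place of the contractible complex of cycles of~\cite{BBM}, we use a complex of level sets of harmonic maps to the circle. Circle-valued maps were used in connection with the complex of cycles by Hatcher and Margalit~\cite{HM}. We shall not need to know whether our complex is contractible, because it receives an equivariant map from Teichm\"uller space.

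The rest of the paper consists of four sections. In Section~\ref{sec:cover}, we relate the Torelli groups of a non-orientable surface and of its double covering, and we state the results that we take from the literature. In Section~\ref{sec:stab}, we bound the cohomological dimension of the stabiliser of a multicurve (Proposition~\ref{prop:stab}). In Section~\ref{sec:harm}, we deduce the upper bound of Theorem~\ref{th:cd}, and we show that the top homology of the stabiliser of a curve injects into that of the whole group. The four results stated above are proved in Section~\ref{sec:hom}.

\section{Torelli groups and the orientable double covering}\label{sec:cover}

From now on, $g\geq 3$ and $N=N_g$. Let $\pi\colon S\to N$ be the orientable double covering, so $S=S_{g-1}$, and let $J$ be its non-trivial deck transformation. Taking orientation-preserving lifts defines an injective homomorphism $\phi\colon MCG(N)\to MCG(S)$, see~\cite{BC} or~\cite[Section~2]{GGM}. It will be convenient to work with the group:
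\begin{equation*}
\T=\T(N)=\Ker\bigl(MCG(N)\to \operatorname{Aut}(H_1(N;\Q))\bigr).
\end{equation*}
The following lemma is essentially contained in~\cite{Ga}.

\begin{lemma}\label{lem:T}
We have $\T=\phi^{-1}(\I(S))$. This group is torsion free, it contains $\I(N)$ as a subgroup of finite index, and $\cd(\T)=\cd(\I(N))<\infty$.
\end{lemma}

\begin{proof}
Write $H_1(S;\Q)=H^+\oplus H^-$, where $J$ acts on $H^{\pm}$ by $\pm 1$. Then $\pi$ identifies $H^+$ with $H_1(N;\Q)$. Since $J$ changes the sign of the intersection form, $H^+$ and $H^-$ are isotropic, and so the form makes them dual to each other. If $f\in MCG(N)$ then $\phi(f)$ preserves the form and both summands. Thus it acts trivially on $H^+$ if and only if it acts trivially on $H_1(S;\Q)$, which proves the first statement. The group $\I(S)$ is torsion free and has finite cohomological dimension, so the same is true of $\T$. Only finitely many automorphisms of $H_1(N;\Z)\cong \Z^{g-1}\oplus\Z_2$ induce the identity on $H_1(N;\Q)$, so $\I(N)$ is of finite index in $\T$. The two dimensions are equal by~\cite[Chapter~VIII]{Br}.
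\end{proof}

Besides~(\ref{eq:bbm}), we shall use the following known results. The Dehn twist about a two-sided simple closed curve $c$ is denoted by $t_c$.

\begin{theorem}\label{th:known}\mbox{}
\begin{enumerate}[(a)]
\item\label{it:birman} If $\Sigma$ is a closed surface of negative Euler characteristic and $k\geq 1$, the forgetful map $MCG(\Sigma;k)\to MCG(\Sigma)$ is surjective with kernel $B_k(\Sigma)$~\cite{Bir,Ko}, and $\cd(B_k(\Sigma))=\cd(P_k(\Sigma))=k+1$~\cite[Theorem~1.2]{GGM}.
\item\label{it:small} The virtual cohomological dimension of $MCG(\Sigma;k)$ is equal to $k-3$ if $\Sigma=S_0$ and $k\geq 3$~\cite{Ha}, to $k-2$ if $\Sigma=N_1$ and $k\geq 2$~\cite{GG,Ko}, and to $k$ if $\Sigma=N_2$ and $k\geq 1$~\cite[Proposition~1.3]{GGM}.
\item\label{it:vautaw} Let $c_1,\ldots,c_l$ be disjoint, pairwise non-isotopic, non-separating simple closed curves in $S$, and suppose that $t_{c_1}^{n_1}\cdots t_{c_l}^{n_l}\in\I(S)$. If $n_i\neq 0$ then $c_i\cup c_j$ separates $S$ for some $j\neq i$~\cite[Theorem~1.1]{Va}.
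\end{enumerate}
\end{theorem}

In this paper, a \emph{multicurve} $M$ in $N$ is a non-empty finite set of disjoint, pairwise non-isotopic simple closed curves, each of which is \emph{two sided and non separating}. The components of the surface obtained by cutting $N$ along $M$ are the \emph{pieces} of $M$. Each piece has negative Euler characteristic and at least two boundary circles. A curve $a\in M$ is called \emph{characteristic} if $N\setminus a$ is orientable. It is then Poincar\'e dual to the first Stiefel-Whitney class $w_1(N)$. Two curves of $M$ form a \emph{bounding pair} if their union is the boundary of an orientable subsurface of $N$.

Each $a\in M$ has two lifts $a_1$ and $a_2=J(a_1)$, and with a suitable numbering, $\phi(t_a)=t_{a_1}t_{a_2}^{-1}$. The lifts of the curves of $M$ are non separating, as one sees by taking the inverse image of a curve that crosses $a$ once. They are pairwise non isotopic, since all of the components of their complement have negative Euler characteristic. In particular, the twists $t_a$, where $a\in M$, are a basis of a free Abelian group, whose elements we call the \emph{multitwists} on $M$.

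\begin{lemma}\label{lem:twists}
Let $M$ be a multicurve in $N$, and let $a\in M$.
\begin{enumerate}[(a)]
\item\label{it:char} If $a$ is characteristic then $t_a\in\T$.
\item\label{it:bp} If $t_a$ appears with non-zero exponent in a multitwist on $M$ that belongs to $\T$, then $a$ is characteristic or belongs to a bounding pair of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $S\setminus(a_1\cup a_2)$ is the orientation covering of $N\setminus a$, so it is disconnected if and only if $a$ is characteristic. In this case, $a_1$ and $a_2$ are homologous up to sign, hence $t_{a_1}t_{a_2}^{-1}\in\I(S)$, and part~(\ref{it:char}) follows from Lemma~\ref{lem:T}.

For part~(\ref{it:bp}), assume that $a$ is not characteristic. By Lemma~\ref{lem:T} and Theorem~\ref{th:known}(\ref{it:vautaw}), there exist $c\in M\setminus\{a\}$ and a lift $c_1$ of $c$ such that $a_1\cup c_1$ separates $S$. Let $U=N\setminus(a\cup c)$. The two sides of $a_1$ lie in different components of $\pi^{-1}(U)$, and applying $J$, so do the two sides of $a_2$. If $\pi^{-1}(U)$ had only two components, they would be joined along $a_2$, and $a_1\cup c_1$ would not separate $S$. Hence $\pi^{-1}(U)$ has at least three components. It follows that $U$ has two components, at least one of which is orientable. Each of them is bounded by $a\cup c$, because neither $a$ nor $c$ separates $N$.
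\end{proof}

\section{Stabilisers of multicurves}\label{sec:stab}

If $M$ is a multicurve in $N$, let $m=m(M)$ be the number of its curves, $v=v(M)$ the number of its pieces, and $u=u(M)$ the number of those pieces that are orientable and of positive genus. The graph dual to $M$ is connected and is not a tree, so $m\geq v$. Let $r=r(M)$ be the rank of the group of multitwists on $M$ that belong to $\T$. We shall use the fact that if a compact, connected, orientable surface is cut along $m'$ interior curves into $v'$ components, $u'$ of which have positive genus, then:
\begin{equation}\label{eq:genus}
\text{the genus of the surface is positive only if $m'-v'+1+u'\geq 1$.}
\end{equation}
Indeed, this genus is the sum of $m'-v'+1$ and of the genera of the components.

\begin{lemma}\label{lem:rank}
For every multicurve $M$ in $N$, we have $r\leq m-v+u$.
\end{lemma}

\begin{proof}
We argue by induction on $m$, for all $g\geq 3$ at once. Suppose first that $M$ contains no bounding pair. Then it contains at most one characteristic curve, since two such curves are homologous modulo $2$, and so form a bounding pair. By Lemma~\ref{lem:twists}, either $r=0$, and there is nothing to prove, or $r=1$ and $M$ contains a characteristic curve $a$. In the second case, $N\setminus a$ is orientable of genus $(g-2)/2>0$. Applying~(\ref{eq:genus}) to the remaining $m-1$ curves gives $m-v+u\geq 1$.

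Now suppose that $M$ contains a bounding pair. Among the orientable subsurfaces bounded by such pairs, choose one, $Z$ say, that is minimal for inclusion, and let $\partial Z=a\cup a'$. The surface $N\setminus\Int(Z)$ is connected. Further, $Z$ is not an annulus, so its genus is positive. Let $c\in M$ be contained in $\Int(Z)$. We claim that $c$ is not characteristic and belongs to no bounding pair.
\begin{enumerate}[(i)]
\item The curve $c$ does not separate $Z$. Otherwise, since it does not separate $N$, it would separate $a$ from $a'$ in $Z$, and the pair $\{a,c\}$ would contradict minimality. So there is a simple closed curve $b\subset\Int(Z)$ that crosses $c$ exactly once.
\item The curve $b$ is two sided, so $c$ is not dual to $w_1(N)$.
\item If $\{c,c'\}$ were a bounding pair then $b$ would meet $c'$, and so $c'\subset\Int(Z)$. One of the two sides of $c\cup c'$ would be disjoint from $N\setminus\Int(Z)$, which again contradicts minimality.
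\end{enumerate}
This proves the claim. By Lemma~\ref{lem:twists}(\ref{it:bp}), the multitwists on $M$ that belong to $\T$ do not involve the curves in $\Int(Z)$.

Let $N'$ be obtained from $N$ by collapsing to a point a subsurface of $\Int(Z)$ that has one boundary circle and the same genus as $Z$. Then $Z$ becomes an annulus. The surface $N'$ is non orientable, and $\chi(N')=\chi(N\setminus\Int(Z))<0$, so its genus is at least $3$. Deleting $a'$ and the curves in $\Int(Z)$ from $M$ gives a multicurve $M'$ in $N'$, whose pieces are homeomorphic to the pieces of $M$ that lie outside $Z$. The multitwists on $M$ that belong to $\T$ and do not involve $a'$ form a group of rank at least $r-1$. They may be considered as multitwists on $M'$. As such they belong to $\T(N')$, because the collapsing map intertwines the two actions and is surjective on homology. Hence $r-1\leq r(M')$.

If $Z$ contains $m_Z$ curves in its interior and $v_Z$ pieces, $u_Z$ of which have positive genus, then by~(\ref{eq:genus}):
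\begin{equation*}
(m-v+u)-\bigl(m(M')-v(M')+u(M')\bigr)=m_Z+1-v_Z+u_Z\geq 1.
\end{equation*}
The result follows from the induction hypothesis applied to $M'$.
\end{proof}

Let $\T_M$ denote the stabiliser in $\T$ of the isotopy class of $M$. The hypothesis of the next proposition is empty if $g\leq 4$, and it will be removed by induction in Section~\ref{sec:harm}.

\begin{proposition}\label{prop:stab}
Suppose that $\cd(\T(N_e))\leq d(e)$ for all $3\leq e\leq g-2$. Then for every multicurve $M$ in $N$:
\begin{equation*}
\cd(\T_M)+v(M)-1\leq d(g).
\end{equation*}
\end{proposition}

\begin{proof}
Let $R_1,\ldots,R_v$ be the pieces of $M$, let $k_i\geq 2$ be the number of boundary circles of $R_i$, and let $\Sigma_i$ be the closed surface obtained by capping each of them with a disc containing one marked point. Set $e_i=2-\chi(\Sigma_i)$. Then $\sum_i k_i=2m$, and the additivity of the Euler characteristic gives:
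\begin{equation}\label{eq:euler}
\sum_{i=1}^v e_i=g-2+2v-2m\leq g-2.
\end{equation}

Let $G$ be the finite-index subgroup of $\T_M$ that preserves each curve of $M$, together with its orientation and its two sides. Cutting along $M$ defines a homomorphism $G\to\prod_i PMCG(\Sigma_i;k_i)$ whose kernel consists of the multitwists that belong to $\T$ (see~\cite[Chapter~3]{FM} and~\cite{St}). This kernel is isomorphic to $\Z^r$. By the Mayer-Vietoris sequence, the kernel of $H_1(R_i;\Q)\to H_1(N;\Q)$ is contained in the span of the boundary classes of $R_i$. So $H_1(\Sigma_i;\Q)$ is an equivariant quotient of a subspace of $H_1(N;\Q)$. The image of $G$ in the $i$\textsuperscript{th} factor thus lies in the subgroup $G_i$ of $PMCG(\Sigma_i;k_i)$ that acts trivially on $H_1(\Sigma_i;\Q)$.

Let $\varepsilon_i=1$ if $\Sigma_i$ is orientable of positive genus, and let $\varepsilon_i=0$ otherwise. We claim that:
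\begin{equation}\label{eq:piece}
\vcd(G_i)\leq \frac{3e_i}{2}+k_i-3-\varepsilon_i.
\end{equation}
We consider four cases, and we use the subadditivity of the cohomological dimension in group extensions~\cite[Chapter~VIII]{Br}.
\begin{enumerate}[(a)]
\item If $\Sigma_i$ is $S_0$, $N_1$ or $N_2$, the claim follows from Theorem~\ref{th:known}(\ref{it:small}).
\item If $\Sigma_i=S_1$ then $G_i$ is the kernel of the forgetful homomorphism onto $MCG(S_1;1)\cong \operatorname{SL}(2,\Z)$. Forgetting the points one at a time shows that it is an iterated extension of $k_i-1$ free groups, so $\cd(G_i)\leq k_i-1$.
\item If $\Sigma_i$ is orientable of genus $e_i/2\geq 2$ then $G_i$ is an extension of $\I(\Sigma_i)$ by $P_{k_i}(\Sigma_i)$. By~(\ref{eq:bbm}) and Theorem~\ref{th:known}(\ref{it:birman}), $\cd(G_i)\leq (3e_i/2-5)+(k_i+1)$.
\item If $\Sigma_i=N_{e_i}$, where $e_i\geq 3$, then $G_i$ is an extension of $\T(N_{e_i})$ by $P_{k_i}(N_{e_i})$. By~(\ref{eq:euler}), the hypothesis applies, and $\cd(G_i)\leq (3e_i/2-4)+(k_i+1)$.
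\end{enumerate}
This proves~(\ref{eq:piece}). Since $\T_M$ is torsion free and of finite cohomological dimension, this dimension is unchanged on passing to a subgroup of finite index. Using~(\ref{eq:euler}),~(\ref{eq:piece}) and Lemma~\ref{lem:rank}, we obtain:
\begin{align*}
\cd(\T_M)&\leq r+\frac{3}{2}(g-2+2v-2m)+2m-3v-u\\
&=\frac{3g}{2}-3+r-m-u\leq \frac{3g}{2}-3-v,
\end{align*}
and it remains to take integer parts.
\end{proof}

\section{Level sets of harmonic maps and the cohomological dimension}\label{sec:harm}

Let $\Teich(N)$ be the Teichm\"uller space of $N$. It is a contractible manifold on which $MCG(N)$ acts properly discontinuously. The torsion-free group $\T$ acts freely, so $\Teich(N)/\T$ is a classifying space of $\T$.

Throughout this section, we fix a two-sided, non-separating simple closed curve $a$ in $N$ together with a co-orientation. Let $x\in H^1(N;\Z)$ be the dual class. It is primitive, and it is fixed by $\T$. For each $X\in\Teich(N)$, the harmonic $1$-form in the class $x$ integrates to a map $f_X\colon N\to\R/\Z$. This map is well defined up to rotations of the circle and isotopies of $N$, and it depends continuously on $X$ in the smooth topology. Locally it is the real part of a non-constant holomorphic function. So it has finitely many critical points, and its gradient has negative index at each of them. The flux of this gradient across a closed co-oriented $1$-manifold only depends on the cohomology class dual to that $1$-manifold. The flux across a component of a regular level set is positive. Hence each such component is two sided and non separating.

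If $\lambda$ is an isotopy class of closed $1$-submanifolds of $N$, let $U_\lambda$ be the set of those $X\in\Teich(N)$ for which $\lambda$ is represented by a regular level set of $f_X$. Regular level sets persist under small perturbations, so the non-empty $U_\lambda$ form an open cover of $\Teich(N)$. They are permuted by $\T$. Let $\Nv$ be the geometric realisation of the nerve of this cover, with its vertices labelled by the classes $\lambda$. A simplex $\sigma=\{\lambda_0,\ldots,\lambda_q\}$ of $\Nv$ is represented by $q+1$ regular level sets of a single map $f_X$. Retaining one curve from each isotopy class that occurs in them, we obtain a multicurve $M(\sigma)$ whose isotopy class only depends on $\sigma$. The stabiliser $\T_\sigma$ of $\sigma$ is contained in $\T_{M(\sigma)}$.

\begin{lemma}\label{lem:dim}
If $\sigma$ is a simplex of $\Nv$ then $\dim(\sigma)\leq v(M(\sigma))-1$.
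\end{lemma}

\begin{proof}
Let $q=\dim(\sigma)$. We may assume that $q\geq 1$. The $q+1$ regular values that represent $\sigma$ cut $\R/\Z$ into $q+1$ intervals. Each interval contains a critical value, for otherwise the level sets above its endpoints would be isotopic. By the Poincar\'e-Hopf theorem, its inverse image has a component of negative Euler characteristic. These $q+1$ components correspond to distinct pieces of $M(\sigma)$.
\end{proof}

Since the action of $\T$ on $\Teich(N)$ is free and properly discontinuous, there is an equivariant, locally-finite partition of unity subordinate to the cover $\{U_\lambda\}$. To construct it, take a partition of unity on the quotient with sufficiently small supports, assign a set $U_\lambda$ to one lift of each support, and translate this choice by $\T$. We thus obtain a continuous equivariant map:
\begin{equation*}
\rho\colon\Teich(N)\to\Nv
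\end{equation*}
that sends each $U_\lambda$ into the closed star of the vertex $\lambda$. Let $B=(\Teich(N)\times\Nv)/\T$ be the Borel construction. The projection $B\to\Teich(N)/\T$ has a section $s$, induced by $X\longmapsto(X,\rho(X))$.

\begin{proposition}\label{prop:upper}
For all $g\geq 3$, we have $\cd(\T)\leq d(g)$. Further, every simplex $\sigma$ of $\Nv$ satisfies:
\begin{equation}\label{eq:cells}
\cd(\T_\sigma)+\dim(\sigma)\leq d(g).
\end{equation}
\end{proposition}

\begin{proof}
By induction on $g$, we may assume that the hypothesis of Proposition~\ref{prop:stab} holds. Together with Lemma~\ref{lem:dim}, that proposition yields~(\ref{eq:cells}). Let $A$ be a $\Z\T$-module. By~\cite[Chapter~VII]{Br}, there is a spectral sequence:
\begin{equation*}
E_1^{q,j}=\prod_{\dim(\sigma)=q}H^j(\T_\sigma;A_\sigma)\Longrightarrow H^{q+j}(B;A),
\end{equation*}
where $\sigma$ runs over representatives of the orbits of simplices, and $A_\sigma$ is $A$ twisted by the orientation character of $\sigma$. So $H^n(B;A)=0$ for all $n>d(g)$ by~(\ref{eq:cells}). The existence of the section $s$ implies that $H^n(\T;A)$ is a direct summand of $H^n(B;A)$, and the result follows.
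\end{proof}

In order to transfer homology from the stabiliser $\T_a$ of $a$ to $\T$, we need to know where $\rho$ sends the surfaces in which $a$ is short. Let $\ell_a(X)$ be the length of the geodesic isotopic to $a$ for the hyperbolic metric $X$.

\begin{lemma}\label{lem:short}
There exists $\eta>0$ such that $X\in U_a$ whenever $\ell_a(X)<\eta$. In particular, $a$ is a vertex of $\Nv$.
\end{lemma}

\begin{proof}
By the collar lemma, it suffices to prove that $X\in U_a$ if $X$ contains a conformal cylinder $C=[-L,L]\times\R/\Z$ whose core is isotopic to $a$, and $L$ is large enough. Let $(y,\theta)$ be the coordinates on $C$. Lift $f_X$ to a proper, real-valued harmonic function $F$ on the infinite cyclic covering of $N$ determined by $x$. Each level set of $F$ projects homeomorphically onto a level set of $f_X$. Rescale $F$ so that the flux across its regular level sets is $1$. The coarea formula then gives:
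\begin{equation}\label{eq:coarea}
\int_{\{t_1\leq F\leq t_2\}}\lvert\nabla F\rvert^2=t_2-t_1 \quad\text{for all $t_1\leq t_2$.}
\end{equation}
The cylinder $C$ lifts to the covering. Its core is dual to $x$, so the flux across it is also $1$. Up to changing the sign of $y$ and adding a constant to $F$, we may thus write $F=y+w$ on $C$, where $w$ is harmonic and has mean zero on each circle $\{y\}\times\R/\Z$.

For $0<y\leq L$, let $E(y)$ be the integral of $\lvert\nabla w\rvert^2$ over $C_y=[-y,y]\times\R/\Z$. The integral of $\lvert\nabla F\rvert^2$ over $C_y$ is equal to $2y+E(y)$. On either boundary circle of $C_y$, the function $w$ vanishes somewhere, and so $\lvert w\rvert\leq\sqrt{E'(y)}$ there by the Cauchy-Schwarz inequality. By the maximum principle, the oscillation of $F$ on $C_y$ is at most $2y+2\sqrt{E'(y)}$. Equation~(\ref{eq:coarea}) now implies that $E(y)^2\leq 4E'(y)$. Integrating this inequality over $[1,L]$, we find that $E(1)\leq 4/(L-1)$.

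If $L$ is large enough, the mean value inequality shows that $\lvert\nabla w\rvert<1/4$ on $C_{1/2}$, and hence that $\lvert w\rvert<1/4$ on $C_{1/2}$. So if $t$ is a regular value of $F$ close to $0$, the set $\{F=t\}\cap C_{1/2}$ is a graph over $\R/\Z$. The flux across this circle is $1$. Any other component of $\{F=t\}$ would carry additional positive flux, so there is none. This level set is therefore isotopic to $a$.
\end{proof}

\begin{proposition}\label{prop:inject}\mbox{}
\begin{enumerate}[(a)]
\item\label{it:injtop} The homomorphism $H_{d(g)}(\T_a;\Q)\to H_{d(g)}(\T;\Q)$ induced by inclusion is injective.
\item\label{it:injone} If $g=4$ and $a$ is characteristic, the kernel of $H_1(\T_a;\Q)\to H_1(\T;\Q)$ is contained in the span of the class of $t_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the homology spectral sequence:
\begin{equation*}
E^1_{q,j}=\bigoplus_{\dim(\sigma)=q}H_j(\T_\sigma;\Q_\sigma)\Longrightarrow H_{q+j}(B;\Q).
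\end{equation*}
The space $H_j(\T_a;\Q)$ is the summand of $E^1_{0,j}$ that corresponds to the vertex $a$. Let $\iota\colon H_j(\T_a;\Q)\to H_j(B;\Q)$ be the restriction to it of the edge homomorphism.

The set $V=\{X \mid \ell_a(X)<\eta\}$ is invariant under $\T_a$, and Fenchel-Nielsen coordinates show that it is contractible. So $V/\T_a$ is a classifying space of $\T_a$, and $\iota$ is induced by $X\longmapsto(X,a)$. By Lemma~\ref{lem:short}, $\rho(V)$ lies in the closed star of $a$. The straight-line homotopy in this star is a $\T_a$-equivariant homotopy from $\rho\vert_V$ to the constant map. Hence $\iota$ is equal to the composition:
\begin{equation*}
H_j(\T_a;\Q)\to H_j(\T;\Q)\stackrel{s_*}{\to}H_j(B;\Q),
\end{equation*}
and it suffices to study $\Ker(\iota)$.
\begin{enumerate}[(a)]
\item By~(\ref{eq:cells}), $E^1_{q,j}=0$ if $q+j>d(g)$. So no non-zero differential arrives at $E_{0,d(g)}$, and $\iota$ is injective in degree $d(g)$.
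\item Since $\chi(N)=-2$, a multicurve has at most two pieces, and $\dim(\Nv)\leq 1$ by Lemma~\ref{lem:dim}. In degree $1$, it follows that $\Ker(\iota)$ is contained in the image of the differential $E^1_{1,1}\to E^1_{0,1}$. Let $\sigma$ be an edge of $\Nv$ that contains the vertex $a$. The multicurve $M=M(\sigma)$ contains $a$ and has two pieces. They are orientable, they have Euler characteristic $-1$, and they have at least two boundary circles, so they are pairs of pants. Thus $m=3$, $v=2$ and $u=0$. The group $PMCG(S_0;3)$ is trivial, so the multitwists are of finite index in $\T_M$, and $r\leq 1$ by Lemma~\ref{lem:rank}. By Lemma~\ref{lem:twists}(\ref{it:char}), $\langle t_a\rangle$ is of finite index in $\T_M$. The image of $H_1(\T_\sigma\cap\T_a;\Q)$ in $H_1(\T_a;\Q)$ therefore lies in the span of the class of $t_a$. So the same is true of the $a$-component of every element in the image of the differential.\qedhere
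\end{enumerate}
\end{proof}

\section{Homological aspects of the Torelli groups}\label{sec:hom}

It remains to find homology in the stabilisers $\T_a$. We shall use the following description. Cut $N$ along $a$, and cap the two boundary circles with discs whose centres are marked points $p$ and $q$. Let $\Sigma$ be the resulting closed surface. A curve $b$ in $N$ that crosses $a$ once becomes an arc in $\Sigma$ that joins $q$ to $p$, and there is a natural isomorphism:
\begin{equation}\label{eq:relative}
H_1(N;\Q)/\langle[a]\rangle\cong H_1(\Sigma,\{p,q\};\Q)=H_1(\Sigma;\Q)\oplus\Q[b].
\end{equation}
The mapping class that pushes $p$ along a loop $\gamma$ acts trivially on $H_1(\Sigma;\Q)$, and it adds $\pm[\gamma]$ to $[b]$. The elements of $\T_a$ fix $x$, so they do not exchange the two sides of $a$. We start with genus $4$.

\begin{lemma}\label{lem:four}
If $g=4$ and $a$ is characteristic then $\T_a\cong\langle t_a\rangle\times\mathbb{F}_\infty$, where $\mathbb{F}_\infty$ is a free group of infinite rank.
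\end{lemma}

\begin{proof}
Here $\Sigma$ is the torus. The curve $a$, counted twice, bounds $N\setminus a$, so $[a]=0$ in $H_1(N;\Q)$. By~(\ref{eq:relative}), the elements of $\T_a$ act trivially on $H_1(\Sigma;\Q)$, and in particular they preserve the orientation of $\Sigma$. Since $t_a\in\T$, cutting along $a$ expresses $\T_a$ as a central extension by $\langle t_a\rangle$ of the subgroup of $PMCG(\Sigma;2)$ that acts trivially on $H_1(\Sigma,\{p,q\};\Q)$. The kernel of the action of $PMCG(\Sigma;2)$ on $H_1(\Sigma;\Q)$ is the point-pushing group $\pi_1(\Sigma\setminus\{q\},p)$, which is free of rank $2$. An element of this group fixes $[b]$ if and only if it belongs to the commutator subgroup. The latter is free of infinite rank, and so the extension splits.
\end{proof}

For the induction step, we recall two consequences of the Lyndon-Hochschild-Serre spectral sequence and of the long exact sequence in homology. First, if $1\to K\to G\to Q\to 1$ is exact, $\cd(K)\leq i$ and $\cd(Q)\leq j$, then:
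\begin{equation}\label{eq:corner}
H_{i+j}(G;\Q)\cong H_j(Q;H_i(K;\Q)).
\end{equation}
Secondly, if $\cd(Q)\leq j$ then the functor $H_j(Q;-)$ sends injections to injections.

\begin{lemma}\label{lem:step}
Let $g\geq 5$, and let $a$ be a two-sided, non-separating curve that is not characteristic. If $H_{d(g-2)}(\T(N_{g-2});\Q)\neq 0$ then $H_{d(g)}(\T_a;\Q)$ is infinite dimensional.
\end{lemma}

\begin{proof}
Here $\Sigma=N_{g-2}$. Set $d=d(g)$, so that $d(g-2)=d-3$. Let $Q$ be the subgroup of $MCG(\Sigma;1)$, with marked point $q$, whose elements preserve a local orientation at $q$ and act trivially on $H_1(\Sigma;\Q)$. Pushing $q$ along a loop reverses the local orientation precisely when the loop is one sided. So if $\widetilde{\Sigma}$ is the orientable double covering of $\Sigma$, the Birman exact sequence restricts to:
\begin{equation*}
1\to\pi_1(\widetilde{\Sigma})\to Q\to\T(\Sigma)\to 1.
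\end{equation*}
By Proposition~\ref{prop:upper}, $\cd(\T(\Sigma))\leq d-3$, and so $\cd(Q)\leq d-1$. The action of $Q$ on $\pi_1(\widetilde{\Sigma})$ is induced by the lifts that fix a chosen point above $q$. These lifts preserve orientation, so $Q$ acts trivially on $H_2(\widetilde{\Sigma};\Q)=\Q$. By~(\ref{eq:corner}) and the hypothesis:
\begin{equation}\label{eq:Q}
H_{d-1}(Q;\Q)\cong H_{d-3}(\T(\Sigma);\Q)\neq 0.
\end{equation}

Since $N\setminus a$ is non orientable, we may choose $b$ to be two sided, and $[a]\neq 0$ in $H_1(N;\Q)$. Hence the elements of $\T_a$ preserve the orientation of $a$ as well as its sides, and no non-trivial power of $t_a$ belongs to $\T$. Cutting along $a$ thus embeds $\T_a$ in $PMCG(\Sigma;2)$, and forgetting $p$ defines a homomorphism $\tau\colon\T_a\to Q$. Its kernel $K$ is a subgroup of the free point-pushing group $\Pi=\pi_1(\Sigma\setminus\{q\},p)$. By~(\ref{eq:relative}), the elements of $K$ are trivial in $H_1(\Sigma;\Q)$.

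Let $h\subset N$ be any one-holed torus that contains $a$. Then $N$ is the connected sum of $\Sigma$ and a torus along $\partial h$, and $N\setminus\Int(h)$ is the complement in $\Sigma$ of a disc that contains $p$ and $q$. Each element of $Q$ is represented by a homeomorphism that is the identity on this disc. Extending it by the identity on $h$ yields an element of $\T_a$. It follows that:
\begin{enumerate}[(i)]
\item $\tau$ is surjective.
\item every element of $Q$ has a preimage under $\tau$ that commutes with $t_{\partial h}$.
\end{enumerate}
The twist $t_{\partial h}$ belongs to $K$, because $\partial h$ separates $N$ and bounds a once-marked disc in $\Sigma$ when $p$ is forgotten. By~(ii), its class in $H_1(K;\Q)$ is invariant under the action of $Q$.

We claim that as $h$ varies, these invariant classes span an infinite-dimensional subspace $W$ of $H_1(K;\Q)$. Let $h_0$ be a regular neighbourhood of $a\cup b$. As an element of $\Pi$, $t_{\partial h_0}$ is a loop $\alpha$ that goes once around the puncture $q$. Choose a surjective homomorphism $\kappa\colon\Pi\to\Z$ that factors through $H_1(\Sigma;\Z)$, and a two-sided element $\gamma\in\Pi$ for which $\kappa(\gamma)\neq 0$ (a square, for example). Pushing $p$ along $\gamma$ preserves the local orientations at $p$ and $q$, so it is induced by a homeomorphism of $N$ that fixes $a$. If $h_n$ is the image of $h_0$ under the $n$\textsuperscript{th} power of this homeomorphism, then $t_{\partial h_n}=\gamma^n\alpha\gamma^{-n}$. We have $K\subset\Ker(\kappa)$, and $\Ker(\kappa)$ is the fundamental group of an infinite cyclic covering of $\Sigma$ from which the points above $q$ have been removed. The elements $\gamma^n\alpha\gamma^{-n}$, where $n\in\Z$, are loops around distinct punctures of this surface. The covering of $\Sigma$ is non compact, so each puncture may be joined to infinity by a proper arc that avoids the others. Intersecting with these arcs shows that the loops are linearly independent in $H_1(\Ker(\kappa);\Q)$, and hence in $H_1(K;\Q)$. This proves the claim.

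Since $K$ is free and $\cd(Q)\leq d-1$, equation~(\ref{eq:corner}) and the remark that follows it give an injection:
\begin{equation*}
H_{d-1}(Q;\Q)\otimes W=H_{d-1}(Q;W)\to H_{d-1}(Q;H_1(K;\Q))\cong H_d(\T_a;\Q).
\end{equation*}
The left-hand side is infinite dimensional by~(\ref{eq:Q}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:top}]
The group $\I(N_g)$ is of finite index in $\T(N_g)$, so by the transfer, $H_j(\I(N_g);\Q)\to H_j(\T(N_g);\Q)$ is surjective for all $j$. It thus suffices to prove that $H_{d(g)}(\T(N_g);\Q)$ is infinite dimensional for all $g\geq 4$. By Proposition~\ref{prop:inject}(\ref{it:injtop}), it is enough to find a curve $a$ for which $H_{d(g)}(\T_a;\Q)$ is infinite dimensional. We argue by induction on $g$.
\begin{enumerate}[(a)]
\item If $g=4$ then $d(g)=2$. Take $a$ to be characteristic. By Lemma~\ref{lem:four}, $H_2(\T_a;\Q)\cong H_1(\mathbb{F}_\infty;\Q)$, which is infinite dimensional.
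\item If $g\geq 5$, take $a$ to be non characteristic. The hypothesis of Lemma~\ref{lem:step} holds, by induction if $g\geq 6$, and because $d(3)=0$ if $g=5$. The result follows from that lemma.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cd}]
By Lemma~\ref{lem:T} and Proposition~\ref{prop:upper}, $\cd(\I(N_g))\leq d(g)$. The opposite inequality is clear if $g=3$, and it follows from Theorem~\ref{th:top} if $g\geq 4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:four}]
Let $a$ be a characteristic curve in $N_4$. By Lemma~\ref{lem:four}, $H_1(\T_a;\Q)$ is infinite dimensional. By Proposition~\ref{prop:inject}(\ref{it:injone}), so is its image in $H_1(\T(N_4);\Q)$. We conclude using the transfer, as in the proof of Theorem~\ref{th:top}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:marked}]
By Theorem~\ref{th:known}(\ref{it:birman}), there is a short exact sequence:
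\begin{equation*}
1\to B_k(N_g)\to\I(N_g;k)\to\I(N_g)\to 1,
\end{equation*}
and Theorem~\ref{th:cd} implies that $\cd(\I(N_g;k))\leq d(g)+k+1$. For the opposite inequality, we use the rational cohomological dimension $\cd_\Q$. The subgroup of $\I(N_g;k)$ that fixes each marked point is an extension of $\I(N_g)$ by $P_k(N_g)$. By the Fadell-Neuwirth fibrations, $P_k(N_g)$ is an iterated extension of $\pi_1(N_g)$ and $k-1$ non-trivial, finitely-generated free groups. It is thus a duality group of dimension $k+1$. In particular, it is of type FP and $\cd_\Q(P_k(N_g))=k+1$. Further, $\cd_\Q(\I(N_g))=d(g)$ by Theorems~\ref{th:cd} and~\ref{th:top}. Over a field, the cohomological dimension is additive in an extension whose kernel is of type FP and whose quotient has finite dimension~\cite[Theorem~5.5]{Bie}. Hence $\cd(\I(N_g;k))\geq d(g)+k+1$.
\end{proof}

\end{document}
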